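\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{{\rm P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}

\begin{document}
\title{Hyperk\"ahler subvarieties for Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

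\section{Introduction}
The moduli space $\M$ of Higgs bundles on a curve is both an integrable system and a hyperk\"ahler manifold, and the mirror symmetry of Kapustin and Witten \cite{KW} uses the two structures together. Branes of type BBB should be supported on hyperk\"ahler subvarieties, so one would like to know what these subvarieties are. In rank one they are linear \cite{Sim}. In higher rank there are examples coming from subgroups, coverings and finite group actions \cite{HS},\cite{FGOP},\cite{Bar}, but the metric is not explicit and it is hard to exclude anything else.

The critical loci ${\mathcal C}_d$, where a rank $2$ Higgs field has $d$ zeros, illustrate the difficulty. Hitchin \cite{Crit} showed that their nondegenerate points form subintegrable systems and asked whether these are hyperk\"ahler. He found that ${\mathcal C}_{2g-2}$ is, and that ${\mathcal C}_1$ is not when the genus $g$ is greater than $2$ and the degree is odd.

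In this paper we classify the hyperk\"ahler subvarieties in rank $2$, over an {\it arbitrary} curve $\Sigma$ of genus $g\ge 2$, assuming that they are invariant under scaling of the Higgs field and have complex dimension at least $8$. The result, Theorem \ref{main}, is that {\it such a subvariety either lies in the flat locus ${\mathcal C}_{2g-2}$, or is the pull-back of an entire component of the moduli space of an orbifold curve.}

The proof has three parts. We show first that a hyperk\"ahler subvariety is a subintegrable system, and that outside the flat case its base is a {\it linear} space of quadratic differentials whose periods define a subvariation of Hodge structure. We then classify such linear spaces in dimension at least $3$, using the Radon transform: they all come from a quotient curve. Finally we descend the Higgs bundles themselves, and integration over a Hecke curve produces the orbifold structure.

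The second part does not involve Higgs bundles, and it also applies to Teichm\"uller space. McMullen, Mukamel and Wright \cite{MMW}, and then the same authors with Eskin \cite{EMMW}, discovered complex surfaces in Teichm\"uller space which are totally geodesic for the Teichm\"uller metric but do not arise from coverings. Totally geodesic submanifolds of dimension greater than one are algebraic and finite in number \cite{Wr}, much is known about their boundaries \cite{AW}, and those which are isometric copies of Teichm\"uller spaces come from coverings \cite{BS}. To our knowledge it has remained open whether there are other examples in higher dimension. We prove in Theorem \ref{teich} that there are none: {\it every totally geodesic complex submanifold of Teichm\"uller space of dimension at least $3$ is a covering construction.}

We do not classify hyperk\"ahler subvarieties of dimension $2$ or $4$, and one case remains in dimension $6$. Enough survives in low dimension, however, to show that no critical locus with $d<2g-2$ along which the zeros move is hyperk\"ahler.

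\section{Two examples}\label{examples}
Let $\M$ be the moduli space of semistable Higgs bundles $(E,\Phi)$ of rank $2$ on $\Sigma$, with $\tr\Phi=0$ and fixed determinant of either parity. Write $\M^s$ for the stable locus and $F(E,\Phi)=\tr\Phi^2/2\in H^0(\Sigma,K^2)$ for the Hitchin map. The complex structure $I$ is that of Higgs bundles and $J$ is that of flat connections \cite{Hit1}.

\begin{definition} A {\it conic hyperk\"ahler subvariety} is an irreducible closed algebraic subvariety $Z\subset\M$ which meets $\M^s$, is invariant under $\Phi\mapsto t\Phi$ for $t\in\C^*$, and is complex analytic for $J$.
\end{definition}

The first example comes from an unramified double cover of $\Sigma$. The direct images of rank one Higgs bundles form a component of ${\mathcal C}_{2g-2}$, which is a flat finite quotient of the cotangent bundle of the Prym variety \cite{Crit}. Hyperk\"ahler subvarieties are totally geodesic, so the conic ones in this locus are the images of the cotangent bundles of translates of abelian subvarieties.

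For the second, let $\hat Y$ be an orbifold curve: a curve $Y$ with integers $m_y\ge 2$ at the points of a finite set $D$. A nonconstant map $\pi:\Sigma\to Y$ is an {\it orbifold map} if $m_y$ divides the ramification index $e_x$ whenever $\pi(x)=y\in D$. Further ramification is allowed. Solutions of the Higgs bundle equations on $\hat Y$ \cite{NS} pull back to solutions on $\Sigma$, and this gives a proper map of moduli spaces of $PGL(2,\C)$-Higgs bundles which is holomorphic in every complex structure. We say that $Z$ is {\it pulled back from $\hat Y$} if, modulo tensoring with line bundles, it is the image of an irreducible component.

We shall need this in parabolic terms. Take a bundle $E_Y$ on $Y$, a line $\ell_y$ in the fibre at each $y\in D$, and a Higgs field with simple poles on $D$ whose residue at $y$ is nilpotent with image in $\ell_y$. Choose integers $0<n_x<e_x$ for the points $x$ over $D$. Define $\Psi(E_Y,\ell,\Phi_Y)$ to be the subsheaf of $\pi^*E_Y$ of sections whose component in the quotient by $\ell_{\pi(x)}$ vanishes to order $n_x$ at $x$. In a frame adapted to this subsheaf the entries of $\pi^*\Phi_Y$ have orders at least
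\begin{equation}
\begin{pmatrix} e_x-1 & e_x-n_x-1\\ n_x-1 & e_x-1\end{pmatrix}
\label{orders}
\end{equation}
so we obtain a holomorphic Higgs bundle on $\Sigma$. The map $\Psi$ multiplies the symplectic form by $\deg\pi$ for any choice of the $n_x$. It is the orbifold pull-back when $n_x/e_x$ depends only on $y=\pi(x)$, with $m_y$ the denominator of this fraction.

\begin{thm}\label{main} Let $Z\subset\M$ be a conic hyperk\"ahler subvariety of dimension at least $8$. Then either $Z\subset{\mathcal C}_{2g-2}$, or $Z$ is pulled back from an orbifold curve by an orbifold map $\Sigma\to\hat Y$.
\end{thm}

The proof occupies the next three sections.

\section{Linear systems of quadratic differentials}
\subsection{Integrability}
Let $X$ be a compact Riemann surface and $V$ a vector space of dimension $k\ge 2$ of meromorphic quadratic differentials on $X$ with at most simple poles. On a Zariski open set $V^0$ the divisor of $q$ consists of a fixed divisor and distinct simple zeros elsewhere, the {\it moving zeros}. The normalization $S_q$ of the curve $\xi^2=q$ is a connected double cover of $X$, with involution $\sigma$ and holomorphic one-form $\lambda=\sqrt q$. The anti-invariant parts of $H^1(S_q,\C)$ form a local system $H$ on $V^0$. For $v\in V$ the form $v/\lambda$ is holomorphic and anti-invariant, and its class is twice the derivative of $[\lambda]$ in the direction $v$.

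\begin{definition} The space $V$ is {\it integrable} if $W=V/\lambda\oplus\overline{V/\lambda}$ is a flat subbundle of $H$.
\end{definition}

The condition is real analytic, so it suffices to check it on a nonempty open subset of $V^0$.

\begin{thm}\label{linear} If $V$ is integrable and $k\ge 3$, there are a holomorphic map $\pi:X\to Y$ and a reduced divisor $D$ on $Y$, with $K_Y^2(D)$ very ample, such that
$$V=\pi^*H^0(Y,K_Y^2(D)).$$
\end{thm}

To find $Y$, factor the map defined by $V$ as
$$X\stackrel{\pi}\longrightarrow Y\stackrel{\psi}\longrightarrow\PP(V^*)$$
where $Y$ is smooth and $\psi$ is birational onto its image. Let $e$ be the degree of $\psi(Y)$. Since $k\ge 3$ we have $e\ge 2$, and $e=2$ only for a conic. Fix $q_0\in V^0$. Then each $q\in V$ is $q_0\,\pi^*f_q$ for a meromorphic function $f_q$ on $Y$ depending linearly on $q$.

For a function or quadratic differential $f$, write ${\mathcal L}_f$ for the rank one local system of its square root. Put ${\mathcal R}=\pi_*{\mathcal L}_{q_0}$, a local system on the complement of a finite set in $Y$. Its monodromy consists of signed permutations, so it is unitary and has a real structure. Each local subsystem ${\mathcal R}'\subset{\mathcal R}$ defines a flat subbundle of $H$ with fibre
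$$H({\mathcal R}')_q=H^1(Y,j_*({\mathcal R}'\otimes{\mathcal L}_{f_q}))$$
where $j$ is the inclusion of the complement of the singular points, and $H({\mathcal R})=H$.

\subsection{The Radon transform}
The first lemma is the standard source of irreducibility for families of twists, as in \cite{Bry},\cite{Katz}.

\begin{lemma}\label{radon} Every flat subbundle of $H$ is $H({\mathcal R}')$ for some ${\mathcal R}'\subset{\mathcal R}$.
\end{lemma}
\begin{prf} The complement of the zero section in $\psi^*\OO(-1)$ maps finitely and birationally onto the punctured cone over $\psi(Y)$ in $V^*$. On a dense open set its points are pairs $(y,t)$, representing the linear form $q\mapsto tf_q(y)$. Let ${\mathcal I}({\mathcal R}')$ be the intersection complex of the cone with coefficients in ${\mathcal R}'\otimes{\mathcal L}_t$. Then ${\mathcal I}({\mathcal R})$ is a semisimple monodromic perverse sheaf, and its subobjects are exactly the ${\mathcal I}({\mathcal R}')$.

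The Fourier transform is an exact equivalence between the categories of monodromic perverse sheaves on $V^*$ and on $V$ \cite{Bry}. The monodromy of ${\mathcal I}({\mathcal R}')$ in the variable $t$ is $-1$, so its stalk at the origin vanishes and we may compute the transform by integrating first over $t$. This replaces ${\mathcal L}_t$ by ${\mathcal L}_{f_q}$, extended by zero over the $e$ moving zeros, where the local monodromy is $-1$. Integrating over $Y$ then shows that on a dense open set of $V$ the transform of ${\mathcal I}({\mathcal R}')$ is $H({\mathcal R}')$, up to a shift.

A flat subbundle of $H$ therefore extends to a summand of the transform of ${\mathcal I}({\mathcal R})$, and this is the transform of some ${\mathcal I}({\mathcal R}')$.
\end{prf}

The second says that holomorphic forms generate a unitary local system with enough branching. Statements of this kind were used by Landesman and Litt \cite{LL}.

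\begin{lemma}\label{generate} Let ${\mathcal R}'\subset{\mathcal R}$ be irreducible with $H({\mathcal R}')\ne 0$, let $q$ be general, and put ${\mathcal U}={\mathcal R}'\otimes{\mathcal L}_{f_q}$. Then the square-integrable holomorphic one-forms with values in ${\mathcal U}$ span the fibre of $K_Y\otimes{\mathcal U}$ at a general point $y$.
\end{lemma}
\begin{prf} These forms are the sections of $K_Y\otimes{\mathcal E}$, where ${\mathcal E}$ is the extension of ${\mathcal U}\otimes\OO$ with local exponents in $(-1,0]$. The dual ${\mathcal E}^*$ is the sheaf of bounded holomorphic sections of ${\mathcal U}^*$. If the forms do not span at $y$, Serre duality gives a section $s$ of ${\mathcal E}^*(y)$ with a pole at $y$.

The function $\log|s|$ is subharmonic away from $y$, and $|s|$ vanishes to order at least $1/2$ at each moving zero. Since its Laplacian has total mass zero, $e/2-1\le 0$. Hence $e=2$ and equality holds, which means that $s$ spans a flat line and has no other zeros. Then $Y=\PP^1$, and ${\mathcal U}$ has rank one and only two singular points. In that case $H^1(Y,j_*{\mathcal U})=0$, contrary to the assumption.
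\end{prf}

\subsection{The classification}
We can now prove Theorem \ref{linear}. By Lemma \ref{radon}, $W=H({\mathcal R}')$, and we may discard the irreducible summands of ${\mathcal R}'$ which contribute no cohomology. By Lemma \ref{generate} the holomorphic forms in $W$ span ${\mathcal R}'\otimes{\mathcal L}_{f_q}$ at a general point. But these forms are
$$v/\lambda=\pi^*(f_v/f_q)\,\lambda,\qquad v\in V,$$
and at each point of $Y$ they are all multiples of $\lambda$. So ${\mathcal R}'$ has rank one. It is determined by $W$, and $W=\overline W$, so it is real and has monodromy $\pm1$.

Over a small disc in $Y$ let $\lambda_1,\dots,\lambda_d$ be the values of $\sqrt q$ on the sheets of $\pi$. We have shown that $(\lambda_1,\dots,\lambda_d)$ is a multiple of a constant vector $(c_1,\dots,c_d)$ which the monodromy preserves up to sign. The monodromy permutes the sheets transitively, so the $c_i^2$ are equal and $q$ descends to $Y$. Thus $V=\pi^*V_Y$. The elements of $V_Y$ have finite area and so at most simple poles, and $W$ is the whole anti-invariant cohomology of the double cover $S_Y$ of $Y$.

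Let $D$ be the divisor of poles and $G$ the divisor of fixed zeros of a general $q\in V_Y$, and let $h$ be the genus of $Y$. The anti-invariant holomorphic forms on $S_Y$ are the $v/\lambda$ with $v$ a section of $K_Y^2(D-\lfloor G/2\rfloor)$. So $V_Y$ is the space of all sections of this line bundle. Its degree is at least $2h-2+e/2$, so it has no base points: either $e\ge 3$ and the degree is at least $2h$, or $Y=\PP^1$. Since all of its sections vanish on $G-\lfloor G/2\rfloor$, we get $G=0$.

Finally $k=3h-3+\deg D$ and $e=k+h-1$. As $k\ge 3$, this gives $e\ge 2h+1$ unless $h=2$ and $D=0$. That case is excluded because $\psi$ is birational. So $K_Y^2(D)$ is very ample, and the theorem is proved.

\begin{rmk} The hypothesis $k\ge 3$ is needed to obtain $e\ge 2$. For a pencil $e=1$, and Lemma \ref{generate} fails. This is the room in which the examples of \cite{MMW},\cite{EMMW} exist.
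\end{rmk}

\subsection{Relative periods}
We shall twice need to know that a point outside $D$ carries a new period.

\begin{lemma}\label{relative} With $Y,D$ as in Theorem \ref{linear}, let $y\notin D$, and let $p,\sigma p\in S_Y$ be the points over $y$. Then on no open subset of $H^0(Y,K_Y^2(D))$ is $\int_{\sigma p}^p\lambda$ a constant linear combination of periods of $\lambda$ over closed cycles.
\end{lemma}
\begin{prf} Such a relation would persist under analytic continuation. By very ampleness, a general $q$ with $q(y)=0$ has simple zeros and has poles at all points of $D$. The periods over closed cycles are holomorphic near such a $q$. But the integral along a short path from $\sigma p$ to $p$ is $q(y)^{3/2}$ times a nonvanishing holomorphic function, and any other path changes it by a period.
\end{prf}

\section{The subintegrable system}
\subsection{Preliminaries}
We recall some facts from \cite{Hit1},\cite{HH}. Let $\Omega$ be the holomorphic symplectic form on $\M^s$ and $\omega$ the K\"ahler form for $I$. The metric is the $L^2$ norm of the harmonic representative $(\dot A,\dot\Phi)$ of a tangent vector. The map $F$ is proper with Lagrangian fibres. A Beltrami differential $\beta$ defines the function $f_\beta=\int_\Sigma\beta F$, whose Hamiltonian vector field $X_\beta$ is represented by $(\beta\Phi,0)$.

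Put $\mu=\|\Phi\|^2/2$. Its gradient generates the action $\Phi\mapsto e^s\Phi$, and is the harmonic projection of $(0,\Phi)$. Hence
\begin{equation}
|\nabla\mu|^2\le 2\mu,\quad\mbox{with equality if and only if }[\Phi,\Phi^*]=0.
\label{grad}
\end{equation}

Let $\lie g$ be the universal bundle of trace-free endomorphisms on $\M^s\times\Sigma$. It has a connection with curvature of type $(1,1)$, and the contraction of the curvature with a tangent vector to $\M^s$, restricted to $\Sigma$, is the $\dot A-\dot A^*$ of the harmonic representative. The class $[\omega]$ is a nonzero multiple of $\int_\Sigma c_2(\lie g)$.

A fixed point of $\C^*$ with $\Phi\ne0$ is stable. It has $E=L_1\oplus L_2$, with $\Phi$ given by a map $b:L_1\to L_2K$ whose divisor $D_b$ has degree $m<2g-2$. Its component of the fixed point set is an unramified cover of the symmetric product $\Sigma^{(m)}$. The tangent space has weights $-1,0,1,2$, with
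$$T_0=H^0(\OO_{D_b}(D_b)),\qquad T_1=H^0(K|_{D_b}),\qquad T_2=H^0(K^2(-D_b)),$$
and $\Omega$ pairs $T_i$ with $T_{1-i}$.

The points which tend to the fixed point as $t\to0$ form its {\it upward flow}, equivariantly isomorphic to $T_1\oplus T_2$. There
\begin{equation}
F(t_1,t_2)=t_2+Q(t_1),\qquad Q(t_1)(x)=t_1(x)^2\ \mbox{ for }x\in D_b,
\label{up}
\end{equation}
with $Q$ quadratic. The first formula follows from homogeneity, and the second holds because at $x$ the Higgs field preserves $L_1$ with eigenvalue $t_1(x)$. The points with $t_1=0$ are the Higgs bundles
\begin{equation}
E=L_1\oplus L_2,\qquad\Phi=\begin{pmatrix}0&c\\ b&0\end{pmatrix}.
\label{real}
\end{equation}

Now let $Z$ be a conic hyperk\"ahler subvariety of dimension $2k>0$, and put $B=F(Z)$. The circle action rotates $J$ into the third complex structure, so $Z$ is trianalytic. By Verbitsky's theorem \cite{Ver} its normalization is smooth over $\M^s$, and the map to $\M^s$ is a hyperk\"ahler immersion. We replace $Z$ by its normalization and write $Z^s$ for the part over $\M^s$. Then
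\begin{equation}
T\M^s|_{Z^s}=TZ^s\oplus(TZ^s)^\perp
\label{split}
\end{equation}
where {\it the complement is orthogonal both for the metric and for $\Omega$}. In particular the Hamiltonian vector field $v_\beta$ of $f_\beta$ on $Z^s$ is the orthogonal projection of $X_\beta$.

\subsection{$Z$ as an integrable system}
\begin{prp}\label{system} The base $B$ has dimension $k$, and the fibres of $Z^s\to B$ have dimension at most $k$. A general fibre of $Z\to B$ lies in $Z^s$ and is a disjoint union of Lagrangian abelian varieties.
\end{prp}
\begin{prf} From $df_\beta=\int\beta\tr\Phi\dot\Phi$ we have $|df_\beta|\le C\|\Phi\|$. The Poisson bracket on $Z^s$ is that of the induced hyperk\"ahler metric, so
$$|\{f_\beta,f_{\beta'}\}|\le C\|\Phi\|^2\le C'(1+\|F\|),$$
the last inequality being the estimate which proves properness in \cite[\S 8]{Hit1}. Under $\Phi\mapsto t\Phi$ the right hand side grows at most like $|t|^2$, whereas the bracket is homogeneous of degree $3$. So the bracket vanishes and $\dim B\le k$. The fibres are isotropic in the symplectic manifold $Z^s$, so they have dimension at most $k$, and $\dim B=k$.

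In even degree the complement of $\M^s$ is the flat space $T^*\!\Pic^0(\Sigma)/\pm1$. Its intersection with $Z$ is conic, analytic for $I$ and $J$, and of dimension less than $2k$. Each component is therefore the image of an affine linear quaternionic subspace invariant under scaling. Such a subspace projects to a subspace of $H^0(\Sigma,K)$ of half its dimension, so it does not dominate $B$.

A general fibre is thus smooth and projective, and the commuting vector fields $v_\beta$ span its tangent bundle.
\end{prf}

\subsection{The base}
\begin{prp}\label{flat} If every fixed point of $Z$ has $\Phi=0$, then $Z\subset{\mathcal C}_{2g-2}$.
\end{prp}
\begin{prf} Let $A$ be a component of a general fibre and put $m(s)=\int_{e^sA}\mu\,\omega^k$. Write $\eta=\nabla\mu$, and split it into components $\eta^T$ tangent to $e^sA$ and $\eta^N$ normal to it. Stokes' theorem gives
$$m'(s)=\int_{e^sA}\left(|\eta|^2\omega^k-k\,d\mu\wedge i_\eta\omega\wedge\omega^{k-1}\right)=\int_{e^sA}|\eta^N|^2\omega^k.$$
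Since $e^sA$ is Lagrangian in the hyperk\"ahler manifold $Z^s$, $|\eta^N|$ is a constant times the norm of the restriction of the holomorphic form $\theta=i_\eta\Omega$. So $m'(s)$ is a constant times $\int i\theta\wedge\bar\theta\wedge\omega^{k-1}$, which depends only on cohomology classes. As $\theta$ has weight one, $m'(s)=Ce^{2s}$.

A nonzero nilpotent Higgs field in $Z$ would tend as $t\to\infty$ to a fixed point with $\mu>0$. So $\mu$ vanishes on $Z\cap F^{-1}(0)$, and by properness $m(s)\to0$ as $s\to-\infty$. It follows that $m'=2m$. But $|\eta^N|^2\le|\eta|^2\le2\mu$, so equality holds in (\ref{grad}) and $[\Phi,\Phi^*]=0$ on $A$.

The eigenlines of $\Phi$ are now holomorphic and orthogonal, hence parallel for the unitary connection. They extend across the zeros of $\tr\Phi^2$ and define an unramified double cover, which is connected by stability. Thus $(E,\Phi)$ is the direct image of a rank one Higgs bundle, and lies in ${\mathcal C}_{2g-2}$.
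\end{prf}

Assume from now on that $Z\not\subset{\mathcal C}_{2g-2}$ and $k\ge 2$. Let $Z_0$ be a component of the fixed point set of $Z$ on which $\mu$ is greatest. It is a compact submanifold of $Z^s$, of dimension $j$ say, and $\Phi\ne0$ on it. Write $T_i^Z$ for the weight spaces of $TZ^s$ along $Z_0$, so that $T_1^Z\cong T^*Z_0$ and $T_2^Z$ has rank $k-j$.

The upward flow in $Z$ of $z_0\in Z_0$ is isomorphic to $T_1^Z\oplus T_2^Z$, and (\ref{up}) holds on it with a suitable $Q$. It contains no nilpotent point other than $z_0$, for such a point would flow to a fixed point with greater $\mu$. So $F$ is finite on the upward flow and maps it {\it onto} $B$.

\begin{lemma}\label{weight2} The bundle $T_2^Z$ is not zero.
\end{lemma}
\begin{prf} Suppose that $j=k$. Then $Q$ defines a morphism from the bundle of lines in $T_1^Z$ to $\PP(B)$, which has dimension $k-1$. It pulls back $\OO(1)$ to $\OO(2)$, so $c_1(\OO(1))^k=0$ and the Segre classes of $T^*Z_0$ vanish in positive degree. In particular $c_1(Z_0)=c_2(Z_0)=0$ rationally. By Yau's theorem \cite{Yau} there is an unramified cover $A\to Z_0$ by an abelian variety.

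Let ${\mathcal D}\subset A\times\Sigma$ be the universal divisor $D_b$. The map $A\to\Sigma^{(m)}$ is finite, so $\OO({\mathcal D})$ is ample on each $A\times\{x\}$. Since $k\ge 2$ it follows that
\begin{equation}
H^0(A\times\Sigma,K(-{\mathcal D}))=H^1(A\times\Sigma,K(-{\mathcal D}))=0.
\label{vanish}
\end{equation}
On $A$ the bundle $T_1$, which is the pull-back of $T^*\Sigma^{(m)}$, is the direct image of $K|_{\mathcal D}$. Its subbundle $T_1^Z$ is trivial, and by (\ref{vanish}) the sections of $T_1^Z$ come from $H^0(\Sigma,K)$.

The K\"ahler form of the fixed component of $\M$ defines a class in $H^1(A,T_1)=H^1({\mathcal D},K)$. By (\ref{split}) the form takes values in $T_1^Z$. So its class is the restriction of an element of $H^1(A,\OO)\otimes H^0(\Sigma,K)$.

On the other hand $\lie g=L\oplus\OO\oplus L^{-1}$ with $L=K(-{\mathcal D})$. Integrating $c_1(L)^2$ over $\Sigma$ shows that $[\omega]$ is a nonzero multiple of $(2g-2-m)\eta_0+\theta_0$, where $\eta_0$ is the class of $x+\Sigma^{(m-1)}$ and $\theta_0$ is pulled back from the Jacobian. In $H^1({\mathcal D},K)$ the class $\theta_0$ comes from $H^1(A,\OO)\otimes H^0(\Sigma,K)$, while $\eta_0$ comes from the generator of $H^1(\Sigma,K)$. These are complementary summands of $H^1(A\times\Sigma,K)$, which injects into $H^1({\mathcal D},K)$ by (\ref{vanish}). Since $m\ne 2g-2$ we have a contradiction.
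\end{prf}

\begin{prp}\label{base} The base $B$ is a linear subspace of $H^0(\Sigma,K^2)$. The general fibre of $Z\to B$ is connected and contains a point of the form (\ref{real}) lying over $Z_0$. Over each prime divisor of $B$ there is a divisor in $Z^s$ of multiplicity one.
\end{prp}
\begin{prf} The total space of $T_2^Z$ has dimension $k$ and consists of points of the form (\ref{real}). A nonzero $q=bc$ determines $D_b$ up to finitely many choices, so by Lemma \ref{weight2} this total space dominates $B$. In other words the linear spaces $T_2^Z(z_0)\subset H^0(K^2)$ have dense union in $B$. By (\ref{up}) and the surjectivity of $F$ on each upward flow, $B$ is invariant under translation by each $T_2^Z(z_0)$. So $B+B\subset B$, and $B$ is linear.

For general $z_0$ the divisor $D_b$ is contained in the divisor of a general $q\in B$. It is therefore the sum of a constant divisor, supported on the base locus of $B$, and distinct points $x_1,\dots,x_r$ which move with $z_0$. An element of $T_1^Z$ which vanishes at all the $x_i$ annihilates $T_0^Z$ and so is zero. By (\ref{up}), $F$ is then \'etale on the upward flow outside the hyperplanes $q(x_i)=0$.

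We can choose $z_0$ so that any given prime divisor of $B$ is not one of these hyperplanes. This proves the last statement. It also shows that the finite part of the Stein factorization of $Z\to B$, onto which each upward flow maps, is unramified in codimension one. As $B$ is a vector space, this finite map is an isomorphism.
\end{prf}

A general element of a linear system has no moving double zero, and this already deals with the critical loci.

\begin{cor} Let $d<2g-2$. The closure of a component of the nondegenerate critical locus ${\mathcal C}^0_d$ of \cite{Crit}, along which the zeros of $\Phi$ are not constant, is not hyperk\"ahler.
\end{cor}

\subsection{The fibres}
Let $A$ be the fibre over a general $q\in B$, and let $\nu:S\to\Sigma$ be the double cover $S_q$, with its form $\lambda$. For $p\in S$ over a point $x$ with $q(x)\ne0$, let $N_p\subset\lie g_x|_A$ be the eigenbundle of $\ad\Phi(x)$ with eigenvalue $2\lambda(p)$. Since $N_{\sigma p}=N_p^{-1}$ and $S$ is connected, $N_p$ is topologically trivial. We obtain a map
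$$u:S\to\Pic^0(A),\qquad u(p)=N_p,$$
whose derivative is an anti-invariant holomorphic one-form with values in $H^1(A,\OO)$.

\begin{prp}\label{integrable} There is a universal constant $\kappa\ne0$ such that, for all $\beta$,
\begin{equation}
[i_{v_\beta}\omega]=\kappa\int_S\beta\lambda\wedge du\ \in H^1(A,\OO).
\label{key}
\end{equation}
The components of $du$ span $B/\lambda$, and the linear system $B$ is integrable.
\end{prp}
\begin{prf} Let $w$ be tangent to $A$, with harmonic representative $(\dot A,\dot\Phi)$. By (\ref{split}), its Hermitian product with $v_\beta$ equals its product with $X_\beta$, which is a multiple of $\int_\Sigma\beta\tr(\Phi\dot A^*)$.

The $(0,1)$-form $w\mapsto\dot A^*(x)$ on $A$ is, up to sign, the mixed component of the curvature of $\lie g$. It therefore represents the derivative with respect to $x$ of the holomorphic bundle $\lie g_x|_A=N_p\oplus\OO\oplus N_p^{-1}$, namely $du\cdot\Phi/2\lambda$. Taking the trace with $\Phi$ gives (\ref{key}).

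Now $\Omega$ identifies the Lie algebra of $A$ with $B^*$, and $\beta\mapsto v_\beta$ is then the transpose of the inclusion $B\subset H^0(K^2)$. Contraction with $[\omega]$ is an isomorphism from this Lie algebra to $H^1(A,\OO)$. So (\ref{key}) says that the components of the quadratic differential $\lambda\,du$ span $B$. Hence $B/\lambda\oplus\overline{B/\lambda}$ is the image of $u^*$ on $H^1(\Pic^0(A),\C)$, and this is locally constant as $q$ varies.
\end{prf}

The curve $\xi^2=q$ may be singular at the base points of $B$, so we need to know where $A$ lies in a singular fibre of $\M$. Let $L\subset\nu^*E$ be the saturated eigensheaf of $\Phi$ on $A\times S$. It is reflexive of rank one, so it is a line bundle. (The universal bundle $E$ may exist only projectively, but we use only quantities which are unaffected by this.) The map $L\otimes\sigma^*L\to\nu^*\Lambda^2E$ vanishes only along divisors $A\times\{p\}$. It follows that $u(p)=L_p\otimes L_{\sigma p}^{-1}$ for all $p\in S$. In particular $u$ vanishes at the ramification points of $\nu$.

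\begin{prp}\label{constant} The inclusion $L\to\nu^*E$ is nowhere zero, and the divisor of zeros of $\Phi$ is constant on $A$.
\end{prp}
\begin{prf} The inclusion vanishes on an effective cycle of codimension two lying over the zeros of $q$. Let $\delta$ be its direct image, an effective divisor on $A$. With $N=L^2\otimes\nu^*\Lambda^2E^*$ we have
\begin{equation}
2\int_\Sigma c_2(\lie g)=\vartheta+4[\delta],\qquad\vartheta=-\int_Sc_1(N)^2.
\label{c2}
\end{equation}

On a dense open subset of $A$ the Higgs field has a fixed divisor of zeros $D_0$. The deformations which preserve $q$ and $D_0$ are given by $H^1(\Sigma,K^{-1}(D_0))$ \cite[\S3]{Crit}, and are spanned by the $X_\beta$. So a translation-invariant vector field $v$ on $A$ agrees at a general point with some $X_\beta$, and then $v=v_\beta$. The derivative of $N|_S$ in the direction $v$ is $2\beta\lambda\in H^1(S,\OO)$.

Since $N$ is topologically trivial along $A$, only the mixed K\"unneth component of $c_1(N)$ contributes to $\vartheta$. Thus $i_v\vartheta$ is a universal multiple of $\int_S\beta\lambda\wedge du$. By (\ref{key}) and (\ref{c2}), so is $i_v[\delta]$. The multiple can be found from a smooth fibre of $\M$ itself, where $\delta=0$, so it is zero. Hence $i_v[\delta]=0$ for all $v$, and the effective divisor $\delta$ is zero.

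Locally $L$ and $\sigma^*L$ are now spanned by nonvanishing sections $s_1,s_2$, and $\Phi$ is a multiple of $\lambda\,s_1s_2/(s_1\wedge s_2)$. The order of $s_1\wedge s_2$ along $S$ is constant on $A$, so the order of $\Phi$ is too.
\end{prf}

It follows that $A$ lies in the generalized Prym variety of the spectral curve of the nowhere vanishing $K(-D_0)$-twisted Higgs field. This Prym variety is a torsor for an extension of $\Prym(S)$ by an affine group, and $A$ is a translate of an abelian subvariety.

\section{Descent}
Now suppose that $k\ge 4$. By Proposition \ref{integrable} and Theorem \ref{linear},
$$B=\pi^*H^0(Y,K_Y^2(D))$$
and $e=\deg K_Y^2(D)\ge k-1\ge 3$. The cover $S$ maps to the double cover $S_Y$ of $Y$, and $du$ is pulled back from $S_Y$. So $u(p)-u(p')$ is constant on each component of the normalization of $S\times_{S_Y}S$. Each component contains a pair of ramification points over a moving zero, where the difference vanishes. Hence {\it $u$ factors through $S_Y$}.

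\subsection{The zeros of the Higgs field}
\begin{prp}\label{iso} Let $y\in Y$ be general and $x,x'\in\pi^{-1}(y)$. There is an isomorphism $\lie g_x\cong\lie g_{x'}$ of Lie algebra bundles on $Z^s$ which takes $\Phi(x)$ to $\Phi(x')$.
\end{prp}
\begin{prf} Trivialize $K_Y$ at $y$, and hence $K$ at $x$ and $x'$. Let $\hat B$ and $\hat Z$ be the double covers of $B$ and $Z^s$ defined by $\xi^2=q(y)$, with involution $\sigma$. Note that $\hat B$ is an affine space. Where $\xi\ne0$ we have the eigenbundles $N\subset\lie g_x$ and $N'\subset\lie g_{x'}$, each dual to its transform by $\sigma$. They are isomorphic on the general fibre of $\hat Z\to\hat B$. So there is a rational isomorphism $\gamma:N\to N'$ whose divisor has no component dominating $\hat B$, and $\varphi=\gamma\,\sigma^*\gamma$ is a rational function on $B$.

We claim that, where $\xi\ne0$, the divisor of $\gamma$ is pulled back from $\hat B$. By Proposition \ref{system} each of its components lies over a prime divisor $\Gamma\subset B$. There is nothing to prove if the general fibre over $\Gamma$ is reduced and irreducible. This leaves finitely many $\Gamma$, which are cones independent of $y$.

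For each of these a general $q\in\Gamma$ has a simple zero on $Y$ which moves with $q$. This is clear unless $\Gamma$ is the cone over the dual variety of $Y$. In that case there are $e-2\ge1$ simple zeros, and they move because the tangent hyperplanes have no common point. So if $\Gamma'$ is a component of $F^{-1}(\Gamma)$ in $Z^s$ and $y$ is general, $q(y)$ has a simple zero along some divisor in $\Gamma'$. It is therefore not a square, and the inverse image $\hat\Gamma'\subset\hat Z$ is irreducible. Hence
$$2\ord_{\hat\Gamma'}\gamma=m'\ord_\Gamma\varphi$$
where $m'$ is the multiplicity of $\Gamma'$. By Proposition \ref{base} some $m'$ equals one, and the claim follows.

After multiplying by a rational function on $\hat B$, we may assume that $\gamma$ is an isomorphism wherever $\xi\ne0$. Then $\varphi$ is a constant times a power of $\xi^2$, and we can arrange that $\varphi=1$. Now $\gamma$ descends to an isomorphism $\rho:\lie g_x\to\lie g_{x'}$ which takes $\Phi(x)$ to $\Phi(x')$ and is defined where $q(y)\ne0$.

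The divisor $q(y)=0$ in $Z^s$ is reduced and irreducible. At its generic point we can choose frames in which
$$\Phi(x)=\Phi(x')=\begin{pmatrix}0&q(y)\\1&0\end{pmatrix}.$$
Then $\rho$ is conjugation by $a_1+a_2\Phi$ for rational functions $a_1,a_2$. It extends across the divisor if $a_1+a_2\xi$ has even valuation. If the valuation is odd we multiply by $\Phi$, which replaces $\gamma$ by $-\gamma$. In either case we obtain an isomorphism in codimension one, and so on all of $Z^s$.
\end{prf}

In particular $\Phi(x)=0$ if and only if $\Phi(x')=0$. Applied to $Z_0$, this says that the moving part of $D_b$ is a union of fibres of $\pi$. So the point (\ref{real}) in the general fibre $A$ has
\begin{equation}
D_b=\pi^*\Delta+\sum a_x\,x
\label{divb}
\end{equation}
where $\Delta$ is part of the divisor of zeros of $q$ on $Y$, and the $a_x$ are constants supported on the base locus of $B$.

\subsection{Parabolic bundles}
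\begin{prp}\label{parabolic} If $\pi(x)\notin D$ then $a_x=e_x-1$. With $n_x=a_x+1$ for $\pi(x)\in D$, the general point of $Z$ is, modulo tensoring with line bundles, $\Psi$ of a parabolic Higgs bundle on $(Y,D)$.
\end{prp}
\begin{prf} If $\pi(x)\notin D$ then $q=bc$ has order $2e_x-2$ at $x$. Suppose that $a_x\ne e_x-1$. Then $b$ and $c$ have different orders, so the leading coefficient of $\Phi$ at $x$ is nilpotent. By Proposition \ref{constant} this holds at every point of $A$, and the lines $L_p$ and $L_{\sigma p}$ over $x$ both equal the kernel of this coefficient. Therefore $u(p)=u(\sigma p)=0$.

The components of $du$ span the anti-invariant holomorphic forms on $S_Y$. So on these forms, integration from the image of $\sigma p$ to the image of $p$ agrees with integration over a rational cycle, locally constant in $q$. This contradicts Lemma \ref{relative}.

If $\pi(x)\in D$ then $q$ has order $e_x-2$ at $x$, so $0<n_x<e_x$. Consider the Higgs bundle of the form (\ref{real}) on $Y$ which has quadratic differential $q$ and for which $b$ has divisor $\Delta-D$, with $\ell_y$ the fibre of the second summand. By (\ref{orders}) its image under $\Psi$ has divisor (\ref{divb}). So it is our point of $A$, up to tensoring with a line bundle.

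The parabolic Higgs bundles on $Y$ with the same determinant and the same $q$ form a torsor for $\Prym(S_Y)$. For all of them the off-diagonal entries in (\ref{orders}) have exactly the orders shown, so their images have the same divisor of zeros $D_0$. These images and $A$ are therefore translates of abelian subvarieties of the same generalized Prym variety, and they have a point in common. Both project onto translates of the pull-back of $\Prym(S_Y)$ in $\Prym(S)$; for $A$ this holds because the projection is the transpose of $u$. The kernel of the projection is affine, so the two coincide.
\end{prf}

Let ${\mathcal P}$ be the space of these parabolic Higgs bundles, with fixed determinant, for which $q$ has a simple zero outside the branch locus of $\pi$. It is smooth and irreducible \cite{BY}. Its image under $\Psi$ consists of stable Higgs bundles, since their spectral curves are irreducible. Tensoring with a line bundle of order two is a hyperk\"ahler isometry, so by Proposition \ref{parabolic} we may regard $\Psi$ as a dominant map ${\mathcal P}\to Z^s$. It is a local isomorphism because it preserves the symplectic form up to a factor.

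\subsection{Hecke curves}
It remains to determine the integers $n_x$.

\begin{prp}\label{hecke} The ratio $n_x/e_x$ is constant on each fibre over $D$.
\end{prp}
\begin{prf} Let $x_1,\dots,x_s$ be the points over $y\in D$, and write $n_i,e_i$ for the corresponding integers. Take a point of ${\mathcal P}$ at which the residue of $\Phi_Y$ at $y$ is zero. The line $\ell_y$ is then unconstrained, and varying it gives a curve $\PP^1\to Z^s$. In fact $\pi^*\Phi_Y$ vanishes to order $e_i-1\ge n_i$ at $x_i$, so we may use a different line at each $x_i$. This gives a map $(\PP^1)^s\to\M^s$ whose restriction to the diagonal is our curve.

On the $i$th factor the family is a modification of length $n_i$ at $x_i$, and the quotient has a filtration by $n_i$ copies of $\OO(1)$. So the degree of $\int_\Sigma c_2(\lie g)$, and hence of $\omega$, on this factor is a fixed nonzero multiple of $n_i$.

Along the diagonal let $\partial_i:T\PP^1\to T\M^s$ be the derivative in the $i$th factor. A tangent vector to $\PP^1$ is given by an element $\zeta\in\lie{sl}(2,\C)$ in a local trivialization of $E_Y$. Its image under $\partial_i$ is represented by the infinitesimal gauge transformation $\chi\zeta$, where $\chi$ is a bump function at $x_i$. This has a pole in the modified bundle, but $[\zeta,\Phi]$ does not.

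Any $w\in TZ^s$ comes from ${\mathcal P}$, and has a representative with $\dot A=0$ and $\dot\Phi=\pi^*\dot\Phi_Y$ near the $x_i$. By Stokes' theorem, up to a constant factor,
$$\Omega(\partial_i\zeta,w)=\Res_{x_i}\tr(\zeta\,\pi^*\dot\Phi_Y)=e_i\Res_y\tr(\zeta\dot\Phi_Y).$$
So $\partial_1/e_1-\partial_2/e_2$ takes values in $(TZ^s)^\perp$. By (\ref{split}) it is orthogonal in the metric to the tangent vectors of the curve.

The pull-back of $\omega$ to $(\PP^1)^s$ defines a class in
$$H^1(\PP^1,T^*(\PP^1)^s|_{\PP^1})=\bigoplus_{i=1}^sH^1(\PP^1,K_{\PP^1}),$$
which is proportional to $(n_1,\dots,n_s)$. We have just shown that its contraction with $\partial_1/e_1-\partial_2/e_2$ is represented by the zero form. Hence $n_1/e_1=n_2/e_2$, and similarly for every pair.
\end{prf}

Let $m_y$ be the denominator of $n_x/e_x$. It is at least $2$ and divides every $e_x$ over $y$, so $\pi$ is an orbifold map and $\Psi$ is the orbifold pull-back. The space ${\mathcal P}$ is open and dense in a component of the orbifold moduli space, and the pull-back is proper. So $Z$ is the image of that component. Together with Proposition \ref{flat} this proves Theorem \ref{main}.

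\begin{rmk} When $\dim Z=6$ the description of $B$ is still valid, and so is the rest of the proof provided that $e\ge3$. The only case left is $Y=\PP^1$ with $\deg D=6$, and there Proposition \ref{iso} can fail. For example if $g=2$, the degree is odd and $Z=\M$, then $\pi$ is the hyperelliptic map but $D_b$ is a single moving point.
\end{rmk}

\section{Teichm\"uller space}
Let ${\mathcal T}_{g,n}$ be the Teichm\"uller space of curves of genus $g$ with $n$ marked points. Its cotangent space at $X$ is the space $Q(X)$ of quadratic differentials with at most simple poles at the marked points. A closed connected complex submanifold $M\subset{\mathcal T}_{g,n}$ is {\it totally geodesic} if it contains the Teichm\"uller disc through any two of its points.

Suppose that $\pi:X\to Y$ is a branched cover and $D\subset Y$ a finite set containing the branch points and the images of the marked points. Suppose also that every unramified point over $D$ is marked. Pulling back complex structures then embeds the Teichm\"uller space of $(Y,D)$ isometrically in ${\mathcal T}_{g,n}$. The image is called a {\it covering construction}.

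\begin{thm}\label{teich} Every totally geodesic complex submanifold $M\subset{\mathcal T}_{g,n}$ of dimension $k\ge3$ is a covering construction.
\end{thm}
\begin{prf} For $X\in M$ let $V_X\subset Q(X)$ be the cone of differentials which generate Teichm\"uller discs in $M$, and let $QM$ be the union of these cones. By \cite{Wr} the image of $M$ in moduli space is closed and algebraic. So $QM$ has closed image, invariant under $GL^+(2,\R)$. By \cite{EMM} and \cite{Fil}, its intersection with each stratum is a finite union of algebraic varieties defined by real linear equations in period coordinates. In particular each $V_X$ is an algebraic cone.

We recall the observation of \cite{BS} that $V_X$ is linear. The Teichm\"uller norm is $C^1$ and strictly convex, so the restriction map $V_X\to T^*_XM$ is a bijection. It is a finite bijective morphism onto a smooth variety, and hence an isomorphism. Its inverse is a polynomial map homogeneous of degree one, and so is linear.

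Thus $QM$ has dimension $2k$. Near a general point $(X,q)$ it is, in period coordinates, a subspace $T$ of dimension $2k$, defined over $\R$, of the cohomology of $S_q$ relative to the points over the zeros and marked points. The image of $T$ in absolute cohomology is flat and real. It contains $V_X/\lambda$, and therefore contains $V_X/\lambda\oplus\overline{V_X/\lambda}$, which also has dimension $2k$. Two things follow. The space $V_X$ is integrable, and $T$ injects into absolute cohomology, so that every relative period is a constant linear combination of absolute periods.

By Theorem \ref{linear}, $V_X=\pi^*H^0(Y,K_Y^2(D))$. An unramified point over $D$ is a pole of $q$, so it is marked. If a ramification point or a marked point of $X$ lay over some $y\notin D$, then $\int_{\sigma p}^p\lambda$ would be a relative period, for $p$ over this point. Since $\lambda$ is pulled back from $S_Y$, this would contradict Lemma \ref{relative}.

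So $\pi$ and $D$ define a covering construction. It is the union of the Teichm\"uller discs through $X$ generated by $V_X$, and this union is $M$.
\end{prf}

The surfaces of \cite{MMW},\cite{EMMW} show that the bound $k\ge3$ cannot be lowered. The spaces $V_X$ for these surfaces are integrable pencils, and it would be interesting to know whether any of them is the base of a four-dimensional hyperk\"ahler variety of parabolic Higgs bundles.

\end{document}
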